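\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newcommand{\N}{\mathcal{N}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\DW}{\mathsf{D}^{\mathsf{W}}}
\newcommand{\bS}{\mathbf{\Sigma}^0}
\newcommand{\bP}{\mathbf{\Pi}^0}
\newcommand{\bD}{\mathbf{\Delta}^0}
\newcommand{\pow}{\mathscr{P}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\res}{{\restriction}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[When Wadge-like hierarchies become semi-well-ordered]
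{The level at which Wadge-like hierarchies become semi-well-ordered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a quasi-Polish space $X$, let $\alpha_X$ be the least ordinal from which on
the $\bD_\alpha$-reductions semi-well-order the Borel subsets of $X$. Motto Ros,
Schlicht and Selivanov proved that $\alpha_X\le\omega$, and that $\alpha_X\le3$ if
$\dim(X)\neq\infty$. We determine all possible values of $\alpha_X$. The bound
$\omega$ is attained by the Hilbert cube and by the Scott domain. The bound $3$ is
attained by every Polish space of dimension other than $-1$, $0$ and $\infty$. Every
integer $n\ge3$ is the value of some compact metrizable space of dimension
$\infty$. So the values taken on Polish spaces are exactly $1,3,4,\dots,\omega$.
As a tool, we extend the Jayne--Rogers theorem to all finite levels: every
$\bD_n$-function between Polish spaces ($n\ge 2$) is continuous on each piece of
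some countable $\bD_n$-partition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Given subsets $A,B$ of a topological space $X$, one says that $A$ is \emph{Wadge
reducible} to $B$ if $A$ is the preimage of $B$ under a continuous self-map of $X$.
On the Borel subsets of the Baire space $\N$ this preorder is a
\emph{semi-well-order}: it is well-founded, and for all $A,B$ either $A$ reduces to
$B$ or the complement of $B$ reduces to $A$. Few other spaces behave so well.
Schlicht \cite{Sch} found infinite antichains in every metric space of positive
dimension, and Duparc and Vuilleumier \cite{DV} showed that the Wadge order on the
Scott domain $P\omega$ is not a well-quasi-order.

Motto Ros, Schlicht and Selivanov \cite{MSS} asked how far the class of reductions
has to be enlarged in order to repair this. Let $\D_\alpha$ be the class of
functions under which preimages of $\bS_\alpha$ sets are $\bS_\alpha$ (the
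$\bD_\alpha$-functions). By the \emph{$\D_\alpha$-hierarchy} on $X$ we always mean
the preorder which the self-maps of $X$ in this class induce on the \emph{Borel}
subsets of $X$. As in \cite{MSS}, a hierarchy is called
\begin{enumerate}[-]
\item \emph{very good} if it is a semi-well-order;
\item \emph{very bad} if it has an infinite antichain and an infinite descending
chain.
\end{enumerate}
Let $\alpha_X$ be the least $\alpha\ge1$ such that the $\D_\beta$-hierarchy on $X$
is very good whenever $\alpha\le\beta<\omega_1$. The main theorem of \cite{MSS}
says that $\alpha_X\le\omega$ for every quasi-Polish space $X$, that
$\alpha_X\le3$ if moreover the transfinite inductive dimension $\dim(X)$ is not
$\infty$, and that the second bound is sharp for several spaces, for instance the
uncountable locally connected Polish ones.

Both upper bounds are obtained by transporting the hierarchy along an isomorphism
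with $\N$, and so are their extensions to bqo-valued functions by Kihara and
Selivanov \cite{KS}. A Polish space of dimension $\infty$ is not
$\D_n$-isomorphic to $\N$ for any finite $n$ \cite[Theorem 4.21]{MSS}, and Kihara
and Pauly \cite{KP} showed that such spaces fall into continuum many finite-level
isomorphism types. These results do not decide whether the hierarchies are very
good. To our knowledge no space with $\alpha_X>3$ was known, and $\alpha_X$ had not
been computed for any Polish space of dimension $\infty$. We prove the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}[(1)]
\item The $\D_2$-hierarchy on a nonempty Polish space $X$ is very good if and only
if $\dim(X)=0$. Hence $\alpha_X=3$ whenever $X$ is Polish and
$0<\dim(X)\neq\infty$.
\item If a quasi-Polish space $X$ contains a strongly infinite-dimensional compact
metrizable space, then $(\pow(\omega),\subseteq)$ embeds into the
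$\D_n$-hierarchy on $X$ for every $3\le n<\omega$. Hence all these hierarchies are
very bad and $\alpha_X=\omega$. This applies to $[0,1]^\omega$, $\RR^\omega$ and
$P\omega$.
\item For every $3\le n<\omega$ there is a compact metrizable space $X$ with
$\dim(X)=\infty$ and $\alpha_X=n$.
\end{enumerate}
Consequently, the set of values of $\alpha_X$ is $\{1,3,4,\dots,\omega\}$ on Polish
spaces and $\{1,2,3,\dots,\omega\}$ on quasi-Polish spaces.
\end{theorem}

Parts (2) and (3) answer \cite[Question 5.30]{MSS}. From (1) and (2) one might
guess that, for Polish $X$, the value of $\alpha_X$ is $1$, $3$ or $\omega$
according to the dimension of $X$. Part (3) refutes this. We also show that the
$\D_2$-hierarchy on $\RR$ is very bad, which answers \cite[Question 5.22]{MSS}.

To get exact values in (3) we need an exact description of $\D_n$. Let $\DW_n$ be
the class of functions which are continuous on each piece of some countable
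partition of their domain into $\bS_n$ (equivalently, $\bD_n$) sets.

\begin{theorem}\label{thm:JR}
$\D_n(X,Y)=\DW_n(X,Y)$ for all Polish spaces $X,Y$ and all $2\le n<\omega$.
\end{theorem}

The case $n=2$ is the theorem of Jayne and Rogers \cite{JR}. The case $n=3$ is due
to Semmes \cite{Sem} for $\N$, and to Ding, Kihara, Semmes and Zhao \cite{DKSZ} in
general. The case $n\ge4$ is recorded as an open problem in
\cite[Section 3]{MSS}. It is the ``flat case'' of the Decomposability Conjecture
\cite{GKN} for Polish domains; see \cite{MR,PS,GKN} for partial results. Day and
Marks have announced a proof of that conjecture from a determinacy hypothesis, of
which we know no published version. Our proof is in $\mathsf{ZFC}$.

Section~\ref{sec:prel} collects preliminaries, and Section~\ref{sec:JR} proves
Theorem~\ref{thm:JR}. In Section~\ref{sec:tame} we give a sufficient condition for
$\alpha_X\le n$ which does not require an isomorphism with $\N$.
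Section~\ref{sec:coding} contains a construction in the Hilbert cube based on
Miller's work on continuous degrees \cite{Mil}. The idea of applying that work to
finite-level Borel maps comes from \cite{KP}. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:deg}.

\section{Notation and preliminaries}\label{sec:prel}

\subsection{Spaces and reducibilities}

We work in $\mathsf{ZFC}$ and follow \cite{Kec} for classical descriptive set
theory. We write $\Ca=2^\omega$ and $\HH=[0,1]^\omega$, and $x_i$ is the $i$-th
coordinate of $x\in\HH$. Quasi-Polish spaces \cite{dB} are, up to homeomorphism,
the $\bP_2$ subspaces of $P\omega$. They include all Polish spaces.

Clearly $\DW_n\subseteq\D_n$. For $n\ge2$, every countable cover of a metrizable
space by $\bS_n$ sets can be shrunk to a partition into $\bS_n$ sets. If
$\emptyset\ne Y\subseteq X$ are quasi-Polish, then the $\D_n$-hierarchy on $Y$
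embeds into that on $X$ for $n\ge3$, and also for $n=2$ when $Y$ is closed
\cite[Corollary 5.5]{MSS}.

\begin{lemma}\label{lem:test}
Let $X$ be an uncountable Polish space whose $\D_n$-hierarchy is very good, where
$n\ge2$. Then every $A\in\bS_n(X)$ has the form $f^{-1}(S)$ with
$f\in\D_n(X,\Ca)$ and $S\in\bS_n(\Ca)$.
\end{lemma}

\begin{proof}
Regard $\Ca$ as a subspace of $X$ and take $S\in\bS_n(\Ca)\setminus\bP_n(\Ca)$.
The set $X\setminus S$ is not $\bS_n$, so it does not reduce to $A$. Hence $A$
reduces to $S$. Compose a reduction with the $\DW_2$ map which fixes $\Ca$
pointwise and sends $X\setminus\Ca$ to a point of $\Ca\setminus S$.
\end{proof}

\subsection{Dimension}

Our reference is \cite{Eng}; the spaces in this subsection are separable and
metrizable. A countable union of closed zero-dimensional sets is zero-dimensional.
Every zero-dimensional subspace embeds into $\Ca$ and is contained in a
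zero-dimensional $G_\delta$ set. A space is \emph{countable-dimensional} if it is a
countable union of zero-dimensional subspaces. For Polish $X$ this is equivalent
to $\dim(X)\neq\infty$. By a theorem of Lelek \cite{Lel}, every Polish space has a
metrizable compactification with countable-dimensional remainder.

A \emph{separator} between disjoint closed sets $A,B$ is the complement of
$U\cup V$, where $U\supseteq A$ and $V\supseteq B$ are disjoint open sets. A
sequence of pairs $(A_i,B_i)$ of disjoint closed sets is \emph{essential} if
$\bigcap_iL_i\neq\emptyset$ whenever each $L_i$ is a separator between $A_i$ and
$B_i$. A space is \emph{strongly infinite-dimensional} if it has an infinite
essential sequence. The pairs of opposite faces of $\HH$ form such a sequence.

\subsection{Category in the fibers of an open map}

Let $\pi\colon Z\to Y$ be a continuous open surjection between Polish spaces. For
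$S\subseteq Z$ put
\[
S^\pi=\{y\in Y\mid S\cap\pi^{-1}(y)\text{ is nonmeager in }\pi^{-1}(y)\}.
\]
The next lemma is well known and goes back to Vaught and Saint Raymond.

\begin{lemma}\label{lem:cat}
If $S\in\bS_n(Z)$ then $S^\pi\in\bS_n(Y)$.
\end{lemma}

\begin{proof}
For open $S$ we have $S^\pi=\pi(S)$. If $S=\bigcup_j(Z\setminus S_j)$ with
$S_j\in\bS_{n-1}$, then by the Baire property $S^\pi$ is the union of the sets
$\pi(V)\setminus(S_j\cap V)^\pi$, for $j\in\omega$ and $V$ in a countable base
of $Z$.
\end{proof}

\subsection{Jumps}

For computability we refer to \cite{Soa,Mos}. Consider finite products of the
spaces $\Ca$, $\N$, $[0,1]$ and $\HH$, with rational boxes as basic open sets. In
each such space $Y$, let $\langle U_e\mid e\in\omega\rangle$ be the standard list
of the effectively open sets. The \emph{jump} of $y\in Y$ is
$y'=\{e\mid y\in U_e\}\in\Ca$ (cf.\ \cite{GKN}), and $y^{(k)}$ is its $k$-th
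iterate. On $\Ca$ this is the Turing jump. We write $u\le_Tv$ if some partial
computable function maps $v$ to $u$. A family of such reductions is \emph{uniform}
if one algorithm performs all of them. The following standard facts will be used
freely.
\begin{enumerate}[(J1)]
\item The map $y\mapsto y^{(k)}$ is $\bS_{k+1}$-measurable. For any sequence of
sets $S_i\in\bS_{k+1}(Y)$ there are $p\in\Ca$ and a computable sequence of indices
$e_i$ with $y\in S_i\iff(p,y)^{(k)}\in U_{e_i}$. We then say that the $S_i$ are
uniformly $\Sigma^0_{k+1}(p)$.
\item We have $u\le_Tu'$ uniformly. From an index for $u\le_Tv$ one computes an
index for $u'\le_Tv'$.
\item The projection of an effectively closed set along a compact factor is
effectively closed, uniformly in an index for the set.
\end{enumerate}

Let $f\colon P\to Y_1$ be continuous, where $P\subseteq Y_0$. A \emph{presentation}
of $f$ is a family of open sets $O_B\subseteq Y_0$, indexed by the basic open sets
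$B\subseteq Y_1$, such that $O_B\cap P=f^{-1}(B)$, and $O_B\cap O_{B'}=\emptyset$
whenever $B\cap B'=\emptyset$. One always exists: take
\[
O_B=\{y\mid d(y,f^{-1}(B))<d(y,P\setminus f^{-1}(B))\},
\]
where $d(y,\emptyset)=\infty$. A presentation is \emph{$p$-computable} if the sets
$O_B$ are uniformly $\Sigma^0_1(p)$.

\section{The Jayne--Rogers theorem at all finite levels}\label{sec:JR}

A function in $\D_n(X,Y)$, for $X,Y$ Polish and $n$ finite, is a union of
countably many continuous partial functions (\cite{MR,PS}; see
\cite[Proposition 3.11]{MSS}). Motto Ros \cite{MR} observed that the pieces can be
taken in $\bS_n$ provided that the graph of the function is $\bS_n$. We show that
this proviso always holds.

\begin{proposition}\label{prop:graph}
Let $X,Y$ be Polish and $3\le n<\omega$. The graph of every $f\in\D_n(X,Y)$ belongs
to $\bS_n(X\times Y)$.
\end{proposition}

As in \cite{GKN}, we start from a theorem of Louveau \cite{Lou}: \emph{if
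$\mathcal K$ and $X$ are Polish and $E\subseteq\mathcal K\times X$ is a Borel set
whose sections $E_K$ are all $\bS_n$, then there is a finer Polish topology $\tau$
on $\mathcal K$ such that $E\in\bS_n((\mathcal K,\tau)\times X)$.} We will test
whether $f(x)=y$ by asking whether $f(x)$ lies in a generic compact set through
$y$. The next lemma supplies the right notion of genericity. Its use of finite side
conditions is modeled on Kumabe--Slaman forcing \cite{SS}.

\begin{lemma}\label{lem:generic}
Let $Y$ be compact metrizable, let $\mathcal K$ be the space of compact subsets of
$Y$, and let $\tau$ be a Polish topology on $\mathcal K$ refining the Vietoris
topology. There are a Polish space $\mathcal G$, a continuous map
$T\colon\mathcal G\to(\mathcal K,\tau)$ and a countable set $M\subseteq Y$ such
that:
\begin{enumerate}[(1)]
\item the set $Z=\{(y,G)\in Y\times\mathcal G\mid y\in T(G)\}$ is closed, and the
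projection $Z\to Y$ is open and surjective;
\item if $y\in Y$ and $y_1\in Y\setminus(M\cup\{y\})$, then
$\{G\in Z_y\mid y_1\in T(G)\}$ is nowhere dense in the section $Z_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a countable base $\mathcal B$ of $Y$ which contains $\emptyset$ and $Y$ and is
closed under finite unions. A \emph{condition} is a pair $p=(F_p,C_p)$ with
$C_p\in\mathcal B$ and $F_p\subseteq C_p$ finite. Put
\[
[p]=\{K\in\mathcal K\mid F_p\subseteq K\subseteq C_p\}.
\]
These sets are nonempty, and $[q]\subseteq[p]$ if and only if $F_p\subseteq F_q$
and $C_q\subseteq C_p$. In that case we say that $q$ \emph{extends} $p$, and we
write $q\ll p$ if in addition $\cl(C_q)\subseteq C_p$. The sets $[p]$ form a base
of a topology $\varrho$ (of Pixley--Roy type) which refines the Vietoris topology.

Let $\langle S_j\mid j\in\omega\rangle$ be a base of $\tau$. Each $S_j$ is Borel
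for the Vietoris topology, so it has the Baire property for $\varrho$. Choose
$\varrho$-open sets $O_j$ and $\varrho$-nowhere dense sets $N_j$ with
$\bigcup_j(S_j\triangle O_j)\subseteq\bigcup_jN_j$. Let $D_j$ be the set of
conditions $p$ such that $[p]\cap N_j=\emptyset$ and $[p]$ is either contained in
or disjoint from $O_j$. Every condition has an extension in $D_j$.

Since $\mathcal B$ is countable, closing off gives a countable set $\PP$ of
conditions, containing $(\emptyset,Y)$, with this property: whenever $p\in\PP$,
$q\in D_j$ and $q\ll p$, there is $\tilde q\in\PP\cap D_j$ with $\tilde q\ll p$ and
$C_{\tilde q}=C_q$. Put $M=\bigcup_{p\in\PP}F_p$. Then:
\begin{enumerate}
\item[$(*)$] if $p\in\PP$, $j\in\omega$, $y\in C_p$, and
$U\supseteq F_p\cup\{y\}$ is open, then there is $q\in\PP\cap D_j$ with $q\ll p$
and $y\in C_q\subseteq U$.
\end{enumerate}
To see this, pick $C\in\mathcal B$ with $F_p\cup\{y\}\subseteq C$ and
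$\cl(C)\subseteq C_p\cap U$. Extend $(F_p\cup\{y\},C)$ to a member of $D_j$, and
apply the closure property of $\PP$.

Let $\mathcal G$ be the set of sequences $G=\langle p_j\mid j\in\omega\rangle$ in
$\PP$ such that $p_0=(\emptyset,Y)$, $p_{j+1}\in D_j$ and $p_{j+1}\ll p_j$. It is
closed in $\PP^\omega$, where $\PP$ is discrete. Put
\[
T(G)=\bigcap_jC_{p_j}=\bigcap_j\cl(C_{p_j}).
\]
Then $T(G)\in[p_j]$ for all $j$. So $T(G)\notin\bigcup_jN_j$, and
$T(G)\in S_j$ if and only if $[p_{j+1}]\subseteq O_j$. Hence $T$ is continuous for
$\tau$, and in particular $Z$ is closed.

Let $\mathcal U\subseteq\mathcal G$ be the nonempty basic open set determined by an
initial segment $p_0,\dots,p_j$. If $y\in C_{p_j}$, repeated use of $(*)$ yields
$G\in\mathcal U$ with $y\in T(G)$. Thus for open $V\subseteq Y$ the projection of
$Z\cap(V\times\mathcal U)$ is $V\cap C_{p_j}$, which proves (1). If moreover
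$y_1\notin M\cup\{y\}$, we can take $U=Y\setminus\{y_1\}$ in the first use of $(*)$
and get $y_1\notin T(G)$. So the set in (2), which is closed, has empty interior in
$Z_y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Embedding $Y$ into $\HH$, we may assume that $Y$ is compact. The set
$\{(K,x)\in\mathcal K\times X\mid f(x)\in K\}$ is Borel, and its sections
$f^{-1}(K)$ are $\bS_n$. Take $\tau$ as in Louveau's theorem and apply
Lemma~\ref{lem:generic}. Since $T$ is continuous for $\tau$, the set
\[
S=\{(x,y,G)\in X\times Z\mid f(x)\in T(G)\}
\]
is $\bS_n$ in $X\times Z$. The projection $\pi\colon X\times Z\to X\times Y$ is an
open surjection, so $S^\pi\in\bS_n(X\times Y)$ by Lemma~\ref{lem:cat}.

If $f(x)=y$, then $S$ contains the whole fiber over $(x,y)$, so $(x,y)\in S^\pi$.
If $f(x)\notin M\cup\{y\}$, then $(x,y)\notin S^\pi$ by
Lemma~\ref{lem:generic}(2). Hence the graph of $f$ equals
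\[
\Big(S^\pi\cap\big(f^{-1}(Y\setminus M)\times Y\big)\Big)\ \cup\
\bigcup_{y\in M}f^{-1}(y)\times\{y\}.
\]
This set is $\bS_n$, because $Y\setminus M\in\bP_2\subseteq\bS_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:JR}]
By \cite{JR} we may assume $n\ge3$. Let $f\in\D_n(X,Y)$, and write
$X=\bigcup_iX_i$ with each $f\res X_i$ continuous. By \cite[Theorem 3.8]{Kec},
$f\res X_i$ extends to a continuous map $f_i\colon G_i\to Y$ on a $G_\delta$ set.
By Proposition~\ref{prop:graph} the sets $\{x\in G_i\mid f(x)=f_i(x)\}$ are
$\bS_n$. They cover $X$, and $f$ is continuous on each of them.
\end{proof}

\section{Very good hierarchies without isomorphisms}\label{sec:tame}

An isomorphism with $\N$ has to respect all $\bS_n$ sets at once. It turns out to
be enough to respect countably many at a time.

\begin{definition}
Let $2\le n<\omega$. A Polish space $X$ is \emph{$n$-tame} if for every countable
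$\mathcal S\subseteq\bS_n(X)$ it can be covered by countably many sets
$H\in\bS_n(X)$, each admitting a continuous injection $\pi\colon H\to\N$ such that
$\pi(S\cap H)\in\bS_n(\pi(H))$ for all $S\in\mathcal S$.
\end{definition}

Note that a zero-dimensional $H$ has this property for every $\mathcal S$, since it
embeds into $\N$. Every nonempty Polish space is a continuous open image of $\N$
\cite[7.14]{Kec}. We compare a set with its preimage under such a map, as
Pequignot does in \cite{Peq}. The proof adapts the Martin--Monk argument for the
well-foundedness of the Wadge order.

\begin{theorem}\label{thm:tame}
Let $X$ be $n$-tame and let $\delta\colon\N\to X$ be a continuous open surjection.
For every Borel $A\subseteq X$ there is $f\in\DW_n(X,\N)$ with
$A=f^{-1}(\delta^{-1}(A))$. Consequently $\alpha_X\le n$.
\end{theorem}

\begin{proof}
The first assertion makes $A$ and $\delta^{-1}(A)$ mutually $\D_n$-reducible. For
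$\beta\ge n$, the map $A\mapsto\delta^{-1}(A)$ then embeds the
$\D_\beta$-hierarchy on $X$ into the very good $\D_\beta$-hierarchy on $\N$, and it
commutes with complements. This gives the second assertion.

Put $B=\delta^{-1}(A)$ and suppose that there is no $f$ as required. Call a Polish
topology on $\N$ an \emph{$n$-topology} if it refines the usual one and consists of
$\bS_n$ sets. Every countable family of $\bS_n$ sets is contained in an
$n$-topology \cite[22.18]{Kec}.

\begin{claim}
Let $\tau$ be an $n$-topology and let $\mathcal V$ be a $\tau$-open cover of $\N$.
There are an $n$-topology $\tau^*\supseteq\tau$ and a continuous map
$h\colon(\N,\tau^*)\to(\N,\tau)$ such that $h^{-1}(B)=\N\setminus B$ and the range
of $h$ is contained in a member of $\mathcal V$.
\end{claim}

\begin{proof}[Proof of the Claim]
We may assume that $\mathcal V$ is countable. For $x\in X$, let $\Gamma(x)$ be the
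complement of the union of all $V\in\tau$ with $x\notin V^\delta$. By the
Lindel\"of property, this union is meager in $\delta^{-1}(x)$ for the usual
topology. So $\Gamma(x)$ is a nonempty $\tau$-closed subset of $\delta^{-1}(x)$,
and for $V\in\tau$ the set $\{x\mid\Gamma(x)\cap V\ne\emptyset\}=V^\delta$ is
$\bS_n$ by Lemma~\ref{lem:cat}. The selection theorem of Kuratowski and
Ryll-Nardzewski \cite{KRN}, applied to the algebra $\bD_n(X)$, gives a
$\bS_n$-measurable map $s\colon X\to(\N,\tau)$ with $s(x)\in\Gamma(x)$. In
particular $s^{-1}(B)=A$.

Apply tameness to the sets $s^{-1}(O)$, with $O$ in a countable base of $\tau$. The
resulting sets $P=H\cap s^{-1}(V)$, for $V\in\mathcal V$, form a countable cover of
$X$ by $\bS_n$ sets. For one of them there is no continuous $f\colon P\to\N$ with
$A\cap P=f^{-1}(B)$, since otherwise we could glue these maps to a reduction in
$\DW_n$. Fix this $P=H\cap s^{-1}(V)$ and the injection $\pi$ attached to $H$.

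Consider the game in which I and II alternately play the entries of $u\in\N$ and
$y\in\N$, respectively, and II wins if either $u\notin\pi(P)$ or
$(u\in\pi(A\cap P)\iff y\in B)$. The game is Borel by the Lusin--Souslin theorem,
hence determined. By the choice of $P$, player II has no winning strategy. A
winning strategy for I gives a continuous $g\colon\N\to\pi(P)$ with
$g(y)\in\pi(A\cap P)\iff y\notin B$.

Let $h=s\circ\pi^{-1}\circ g$. Its range lies in $V$, and
$h^{-1}(B)=\N\setminus B$. For $O$ in our base, the set
$h^{-1}(O)=g^{-1}(\pi(s^{-1}(O)\cap H))$ is $\bS_n$. Take for $\tau^*$ an
$n$-topology containing all these sets $O$ and $h^{-1}(O)$.
\end{proof}

We now define $n$-topologies $\tau_j$, with complete metrics $d_j$, and continuous
maps $h_j^0,h_j^1\colon(\N,\tau_{j+1})\to(\N,\tau_j)$. Let $\tau_0$ be the usual
topology. At step $j$, let $\mathcal V$ consist of those $V\in\tau_j$ such that
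$h_i^{\varepsilon_i}\circ\dots\circ h_{j-1}^{\varepsilon_{j-1}}(V)$ has
$d_i$-diameter at most $2^{-j}$ for all $i\le j$ and all
$\varepsilon_i,\dots,\varepsilon_{j-1}\in\{0,1\}$. Only finitely many continuous
maps are involved, so $\mathcal V$ covers $\N$. The Claim gives $\tau^*$ and $h$. A
second application, to $\tau^*$ and the trivial cover, gives
$\tau_{j+1}\supseteq\tau^*$ and $\tilde h$. Put $h_j^1=h$ and
$h_j^0=h\circ\tilde h$. Both ranges lie in the same member of $\mathcal V$. The map
$h^0_j$ preserves membership in $B$, and $h^1_j$ reverses it.

For $\varepsilon\in\Ca$ and $i\in\omega$, the limit
\[
y_i(\varepsilon)=\lim_{j\to\infty}
h_i^{\varepsilon_i}\circ\dots\circ h_j^{\varepsilon_j}(0^\omega)
\]
exists in $\tau_i$. It is continuous in $\varepsilon$, depends only on
$\varepsilon_i,\varepsilon_{i+1},\dots$, and satisfies
$y_i(\varepsilon)=h_i^{\varepsilon_i}(y_{i+1}(\varepsilon))$. So changing any one
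digit of $\varepsilon$ changes its membership in the Borel set
$\{\varepsilon\mid y_0(\varepsilon)\in B\}$. No set with the Baire property behaves
in this way.
\end{proof}

\section{Coding reals into points of the Hilbert cube}\label{sec:coding}

In this section we code an arbitrary $w\in\N$ into a point of $\HH$ in such a way
that the jump of the point recovers $w$, while each computable map from the point
to $\Ca$ sees only finitely much of $w$.

Fix the increasing embedding $\iota\colon\Ca\to[\frac14,\frac34]$ given by
$\iota(y)=\frac14+\sum_jy(j)3^{-j-1}$. For a binary string $\sigma$ put
$I_\sigma=[\iota(\sigma0^\omega),\iota(\sigma1^\omega)]$, and let
$t_j=\iota(0^j10^\omega)$.

\begin{definition}
A compact set $W\subseteq\Ca\times\HH$ is \emph{large} if every section $W_z$ meets
$\bigcap_eL_e$ whenever each $L_e$ is a separator in $\HH$ between the faces
$\{x_{2e}=0\}$ and $\{x_{2e}=1\}$.
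\end{definition}

For example, $\Ca\times\HH$ is large.

\begin{lemma}\label{lem:large}
Every strongly infinite-dimensional compact metrizable space $K$ contains a
homeomorphic copy of a large set.
\end{lemma}

\begin{proof}
Let $(A,B),(A_0,B_0),(A_1,B_1),\dots$ be essential in $K$. Using Urysohn functions
in the even coordinates, embed $K$ into $\HH$ so that $A_e\subseteq\{x_{2e}=0\}$
and $B_e\subseteq\{x_{2e}=1\}$. Let $\rho\colon K\to[0,1]$ be continuous, equal to
$0$ on $A$ and to $1$ on $B$. The set
$W=\{(z,x)\in\Ca\times K\mid\rho(x)=\iota(z)\}$ is homeomorphic to
$\rho^{-1}(\iota(\Ca))$. It is large because each $W_z$ is a separator in $K$
between $A$ and $B$.
\end{proof}

A \emph{code} $\Phi$ is a sequence of pairs $(V_{j,0},V_{j,1})$ of disjoint open
subsets of $\HH$. It defines a partial map from $\HH$ to $\Ca$: we put $\Phi(x)=y$
if $x\in V_{j,y(j)}$ for all $j$. Write
$V_\sigma(\Phi)=\bigcap_{j<|\sigma|}V_{j,\sigma(j)}$. A code is
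\emph{$z$-computable} if its sets are uniformly $\Sigma^0_1(z)$.

Let $\Phi^z_e$ be the code obtained when the $e$-th machine with oracle $z$
enumerates boxes into the sets $V_{j,i}$, any box which would violate disjointness
being discarded. Every $z$-computable code is of this form. If $\Phi$ is a
$z$-computable code and $\Psi$ is a Turing functional, then the sets
$\bigcup\{V_\sigma(\Phi)\mid\Psi(z,\sigma)(j)=i\}$ form a $z$-computable code,
which sends $x$ to $\Psi(z,\Phi(x))$ whenever the latter is defined.

\begin{proposition}\label{prop:coding}
Let $W$ be large and effectively closed. There are maps
$\varphi\colon\Ca\times\N\to W$ and $\psi\colon\Ca\times\HH\to\N$, and points
$a(z,\sigma)\in[0,1]^{|\sigma|}$ for $z\in\Ca$ and $\sigma\in\omega^{<\omega}$,
such that:
\begin{enumerate}[(H1)]
\item $\varphi(z,w)=(z,x)$, where $x\res s=a(z,w\res s)$ for all $s$; moreover
$(z,a(z,\sigma))'\le_Tz'$ uniformly in $z$ and $\sigma$;
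\item $\varphi(z,w)'\le_T(z',w)$ uniformly;
\item $\psi(\varphi(z,w))=w$, and $\psi(u)\le_Tu'$ uniformly for all
$u\in\Ca\times\HH$;
\item if $\varphi(z,w)=(z,x)$ and $\Phi^z_e(x)$ is defined, then
$x_{2e}=\iota(\Phi^z_e(x))$; in particular $(z,\Phi^z_e(x))'\le_Tz'$.
\end{enumerate}
\end{proposition}

The points we use are a version of Miller's diagonally non-computably
diagonalizable sequences. The proof combines his realization of Scott ideals
\cite{Mil} with the low basis theorem and Friedberg's jump inversion.

\begin{proof}
Let $F$ be the effectively closed set of all $(z,x)\in W$ such that
\[
x\in V_\sigma(\Phi^z_e)\ \Longrightarrow\ x_{2e}\in I_\sigma
\qquad\text{for all }e\text{ and }\sigma.
\]
Every point of $F$ satisfies the equation in (H4). For fixed $z$ and $e$, consider
the open sets
\[
\bigcup_\sigma\big(V_\sigma(\Phi_e^z)\cap\{x_{2e}<\min I_\sigma\}\big)
\quad\text{and}\quad
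\bigcup_\sigma\big(V_\sigma(\Phi_e^z)\cap\{x_{2e}>\max I_\sigma\}\big).
\]
They are disjoint, because the intervals $I_\sigma$ with
$x\in V_\sigma(\Phi^z_e)$ are nested. Taking $\sigma$ empty shows that they contain
the faces $\{x_{2e}=0\}$ and $\{x_{2e}=1\}$, respectively. As $W$ is large, every
section $F_z$ is nonempty.

For $P\subseteq\Ca\times\HH$ and $a\in[0,1]^s$, write
$P[z,a]=\{x\mid(z,x)\in P,\ x\res s=a\}$.

\begin{claim}
If $P\subseteq F$ is effectively closed and $P[z,a]\ne\emptyset$, then there is $c$
such that $P[z,a]$ meets $\{x_c=t_j\}$ for every $j$.
\end{claim}

\begin{proof}[Proof of the Claim]
The pairs $(\{x_i<q\},\{x_i>q\})$, for $i<s$ and $q\in\QQ\setminus\{a_i\}$, form a
computable code. It takes a constant value $b$ on $\{x\mid x\res s=a\}$, and
$a\le_Tb$. (For $s=0$ use a constant code.) Given $e$, let $\Psi_e$ be a functional
which, on input $(z,b)$, searches for a $j$ with
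$P[z,a]\cap\{x_{2e}=t_j\}=\emptyset$, and outputs $0^j10^\omega$ for the first one
found. This is possible by (J3). By the recursion theorem there is $e$ such that
$\Phi^z_e$ is the composition of our code with $\Psi_e$. If the search found some
$j$, every $x\in P[z,a]$ would satisfy $x_{2e}=\iota(\Phi^z_e(x))=t_j$, which is
absurd. So $c=2e$ works.
\end{proof}

Fix $z$ and $w$. At the start of stage $s$ we have an index of an effectively
closed set $P_s\subseteq F$, a point $a=a(z,w\res s)$ with $P_s[z,a]\ne\emptyset$,
and an index for $(z,a)'\le_Tz'$. Initially $P_0=F$. The stage has three steps.
\begin{enumerate}[(a)]
\item Let $P=P_s\setminus U_s$ if $(P_s\setminus U_s)[z,a]\ne\emptyset$, and let
$P=P_s$ otherwise.
\item Take the least $c$ as in the Claim, and put
$P_{s+1}=P\cap\{x_c=t_{w(s)}\}$.
\item Let $Q_0$ be the projection of $P_{s+1}$ to $\Ca\times[0,1]^{s+1}$. Put
$Q_{e+1}=Q_e\setminus U_e$ if this set has a nonempty section at $(z,a)$, and
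$Q_{e+1}=Q_e$ otherwise. By compactness the sections of the $Q_e$ at $(z,a)$ have a
common point $a_s$. The choices made determine $(z,a,a_s)'$, and hence $a_s$. Put
$a(z,w\res(s+1))=(a,a_s)$.
\end{enumerate}
By (J3), each question asked is a $\Pi^0_1$ question about $(z,a)$; this includes
whether a given $c$ is as in the Claim. So all of them are answered by $(z,a)'$.
Therefore the indices at the start of stage $s$, the decision in (a) and the number
$c$ are computed uniformly from $z'$ and $w\res s$.

Let $x=(a_0,a_1,\dots)$ and $\varphi(z,w)=(z,x)$. The sets $P_s$ are closed and
decreasing, so $(z,x)\in\bigcap_sP_s$. This gives (H1) and (H4). Also
$(z,x)\in U_s$ exactly when the second alternative occurs in (a), which gives (H2).

Finally, for arbitrary $u=(z,x)$ define $\psi(u)$ recursively. Let $c$ be the
number determined as above by $z$ and $\psi(u)\res s$. Put $\psi(u)(s)=j$ if
$x_c=t_j$, and $\psi(u)(s)=0$ if there is no such $j$. The set
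$\{t_j\mid j\in\omega\}$ is a difference of two effectively closed sets, so $u'$
decides which case occurs and finds $j$. This gives (H3).
\end{proof}

\section{Degree structures in Polish and quasi-Polish spaces}\label{sec:deg}

\subsection{Spaces of positive dimension}

The next result was proved in \cite[Proposition 5.16]{MSS} for locally connected
spaces. We have to cover totally disconnected spaces as well.

\begin{theorem}\label{thm:two}
If $X$ is Polish and $\dim(X)>0$, then the $\D_2$-hierarchy on $X$ is not very
good.
\end{theorem}

\begin{proof}
Let $Y$ be the complement of the union of all zero-dimensional open subsets of $X$.
By the sum theorem for closed sets, $Y$ is nonempty and has no nonempty
zero-dimensional relatively open subset. In particular $Y$ is perfect. From now on
topological notions refer to $Y$.

Call a pair $(a,V)$ \emph{tight} if $V$ is a regular open neighborhood of $a$ which
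contains no clopen neighborhood of $a$. Then $\partial V\ne\emptyset$. Every
nonempty open set contains $\cl(V)$ for tight pairs $(a,V)$ with $V$ of arbitrarily
small diameter.

\begin{claim}
Every nonempty open set $U$ contains closed nowhere dense sets $K\subseteq N$ such
that $f^{-1}(S)\cap N\ne K$ for all continuous $f\colon U\to\Ca$ and all
$S\in\bS_2(\Ca)$.
\end{claim}

\begin{proof}[Proof of the Claim]
Take a nonempty open $G$ with $\cl(G)\subseteq U$. Running through a base of $G$,
choose tight pairs $(a_k,V_k)$ such that the sets $\cl(V_k)$ are pairwise disjoint
subsets of $G$, $\diam(V_k)\le2^{-k}$, and $\bigcup_kV_k$ is dense in $G$. Put
$K=\cl(\bigcup_k\partial V_k)$, and let $N$ consist of $K$ and the points $a_k$.
Then $N$ is closed, $K\cap V_k=\emptyset$ and $N\cap V_k=\{a_k\}$. So $N$ is
nowhere dense.

Let $b\in\partial V_k$. Since $V_k$ is regular, $b$ lies in the closure of
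$G\setminus\cl(V_k)$, and hence in that of $\bigcup_{l\ne k}V_l$. But
$b\notin\cl(V_l)$ for $l\ne k$, so every neighborhood of $b$ meets infinitely many
$V_l$. Consequently, every open set which meets $K$ contains some $\cl(V_l)$.

Suppose that $f^{-1}(S)\cap N=K$. By the Baire category theorem in $K$, there are a
closed set $C\subseteq S$ and an open set $O$ with
$\emptyset\ne O\cap K\subseteq f^{-1}(C)$. Pick $l$ with $\cl(V_l)\subseteq O$.
Then $f(\partial V_l)\subseteq C$, while $f(a_l)\notin S$. Let $E\subseteq\Ca$ be a
clopen neighborhood of $f(a_l)$ disjoint from $C$. The set
$f^{-1}(E)\cap V_l=f^{-1}(E)\cap\cl(V_l)$ is clopen and contains $a_l$,
contradicting tightness.
\end{proof}

Let $\langle G_j\mid j\in\omega\rangle$ be a base of $Y$ consisting of nonempty
sets. Recursively apply the Claim to $G_j\setminus\bigcup_{i<j}N_i$ to get
$K_j\subseteq N_j$. The set $A=\bigcup_jK_j$ is in $\bS_2(X)$, and
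$A\cap N_j=K_j$. Suppose that $A=f^{-1}(S)$ with $f\in\D_2(X,\Ca)$ and
$S\in\bS_2(\Ca)$. By the Jayne--Rogers theorem and the Baire category theorem, some
$f\res G_j$ is continuous. This contradicts the choice of $K_j$ and $N_j$. Now
apply Lemma~\ref{lem:test}.
\end{proof}

If $X$ contains an arc, one gets more by placing the sets used in
\cite[Proposition 5.20]{MSS} side by side.

\begin{proposition}
If a Polish space contains a copy of $[0,1]$, then $(\pow(\omega),\subseteq)$
embeds into its $\D_2$-hierarchy. In particular, the $\D_2$-hierarchy on $\RR$ is
very bad.
\end{proposition}

\begin{proof}
It suffices to treat $[0,1]$. Let $L_k=[2^{-2k-1},2^{-2k}]$. By
\cite[Lemma 5.19]{MSS} there is $T_k\subseteq L_k$ whose trace on each
nondegenerate subinterval of $L_k$ is in $\bS_{k+2}\setminus\bP_{k+2}$. For
$I\subseteq\omega$ put $A_I=\bigcup_{k\in I}T_k$. If $I\subseteq J$, then $A_I$
reduces to $A_J$ by the $\DW_2$ map which is the identity on $\bigcup_{k\in I}L_k$
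and $0$ elsewhere.

Suppose that $k\in I\setminus J$ and that $f\in\D_2$ reduces $A_I$ to $A_J$. The
intervals $L_l$ with $l\in J$, together with the complement of their union, form a
$\bS_2$-partition of $[0,1]$. By the Jayne--Rogers and Baire theorems, there is a
nondegenerate closed interval $L\subseteq L_k$ which $f$ maps continuously into one
piece. Since $L$ meets both $T_k$ and its complement, that piece is some $L_l$ with
$l\ne k$, and $f(L)$ is a nondegenerate interval. Now $T_k\cap L$ is the preimage
of $T_l\cap f(L)$ under a continuous surjection of compact spaces. By Saint
Raymond's theorem \cite[Lemma 5.18(1)]{MSS}, the two sets belong to the same
classes $\bS_\alpha$ for $\alpha\ge2$. This contradicts $l\ne k$.
\end{proof}

\subsection{Strongly infinite-dimensional compact spaces}

\begin{theorem}\label{thm:omega}
Let $W$ be large. There are Borel sets $A_I\subseteq W$, for $I\subseteq\omega$,
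such that for every $2\le n<\omega$ the set $A_I$ is $\D_n$-reducible to $A_J$ in
$W$ if and only if $I\subseteq J$.
\end{theorem}

\begin{proof}
Relativizing all effective notions to a fixed oracle, we may assume that $W$ is
effectively closed. Take $\varphi$ and $\psi$ from Proposition~\ref{prop:coding}.
Let $\Ca_k$ be the set of $z\in\Ca$ which begin with $0^k1$, and put
\begin{align*}
R_k(z)&=\{w\in\N\mid w\le_Tz^{(\omega+k+1)}\text{ and }
w\not\le_Tz^{(\omega+k)}\},\\
A_I&=\{\varphi(z,w)\mid z\in\Ca_k\text{ and }w\in R_k(z)\text{ for some }k\in I\}.
\end{align*}
The sets $A_I$ are Borel, since $\varphi$ is a Borel injection. If $I\subseteq J$,
we get a $\DW_2$ reduction of $A_I$ to $A_J$ by fixing the points of $W$ over
$\bigcup_{k\in I}\Ca_k$ and sending all others to one point over $0^\omega$.

Suppose now that $k\in I\setminus J$ and that $f\in\D_n(W,W)$ reduces $A_I$ to
$A_J$. By Theorem~\ref{thm:JR}, $W$ is a countable union of $\bS_n$ sets on which
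$f$ is continuous. Choose $z\in\Ca_k$ such that these sets are $\Sigma^0_n(z)$ and
the restrictions of $f$ to them have $z$-computable presentations. Let
$d=z^{(\omega+k)}$, and let $w\le_Td'$ be an element of $\N$ which is $1$-generic
relative to $d$. Then $w\in R_k(z)$.

Let $P$ be a piece containing $u=\varphi(z,w)=(z,x)$, and let $\langle O_B\rangle$
be the presentation of $f\res P$. Since $u\in A_I$, the point $v=f(u)$ is in $A_J$.
Thus
\[
v=\varphi(\hat z,\hat w)=(\hat z,\hat x),\qquad\text{where }\hat w\in R_l(\hat z)
\text{ for some }l\ne k.
\]

\begin{claim}
$v'\le_Td$.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose first that no coordinate of $\hat x$ belongs to $\iota(z)+\QQ$. From the
sections at $z$ of the sets $O_B$ we obtain a $z$-computable code $\Phi$ such that
$\Phi(x)$ lists the digits of $\hat z$ and, for each $i\in\omega$ and $q\in\QQ$,
whether $\hat x_i<\iota(z)+q$ or $\hat x_i>\iota(z)+q$. Then
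$v\le_T(z,\Phi(x))$, so $v'\le_Tz'\le_Td$ by (H4).

Suppose instead that $\hat x_i\in\iota(z)+\QQ$. Then $z\le_T\hat x_i$, so
$z'\le_T\hat z'$ by (H1). On the other hand, $\hat z$ is the value at $x$ of a
$z$-computable code, so $\hat z'\le_Tz'$ by (H4). Hence
$\hat z^{(\omega+j)}\equiv_Tz^{(\omega+j)}$ for all $j$. Since $v\le_Tu$, (H2) and
(H3) give
\[
\hat w\le_Tv'\le_Tu'\le_T(z',w)\le_Tz^{(\omega+k+1)}.
\]
As $\hat w\not\le_Tz^{(\omega+l)}$ and $l\ne k$, it follows that $l<k$. So
$\hat w\le_Tz^{(\omega+l+1)}\le_Td$, and $v'\le_T(\hat z',\hat w)\le_Td$ by (H2).
\end{proof}

Consider the sets
\begin{align*}
E&=\{y\in\N\mid\varphi(z,y)\in P\},\\
O&=\{y\in\N\mid\varphi(z,y)\in O_B\text{ for some basic }B\text{ with }v\notin B\}.
\end{align*}
For $y\in E$ we have $y\notin O\iff f(\varphi(z,y))=v$. In particular
$w\in E\setminus O$. By (H2) and the Claim, $O$ is $\Sigma^0_1(d)$, so by
genericity it misses a neighborhood of $w$. The set $E$ is arithmetical in $z$, and
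$w$ is arithmetically generic over $z$, so $E$ is comeager in a neighborhood of
$w$. Hence $E\setminus O$ is uncountable. Pick $y\in E\setminus O$ outside the
countable set $R_k(z)$. Then $\varphi(z,y)\notin A_I$, whereas
$f(\varphi(z,y))=v\in A_J$. This is a contradiction.
\end{proof}

\subsection{The intermediate values}

\begin{theorem}\label{thm:finite}
For every $3\le n<\omega$ there is a compact metrizable space of dimension $\infty$
which is $n$-tame and whose $\D_{n-1}$-hierarchy is not very good.
\end{theorem}

Like the examples of \cite{KP}, our space is a compactification of the graph of a
function from $\Ca$ to $\HH$. We need two lemmas. The first rests on the
observation behind the almost totality of continuous degrees \cite{AIMS}: for any
oracle, the points of $\HH$ outside a suitable zero-dimensional set compute that
oracle.

\begin{lemma}\label{lem:lightface}
Let $n\ge3$, and let $X=\{\xi(z)\mid z\in\Ca\}$ be a $G_\delta$ subset of
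$\Ca\times\HH$, where $\xi(z)$ has first coordinate $z$. If
$\xi(z)^{(n-1)}\le_Tz^{(n-1)}$ uniformly, then $X$ is $n$-tame.
\end{lemma}

\begin{proof}
Given a countable $\mathcal S\subseteq\bS_n(X)$, choose $p\in\Ca$ such that each
member of $\mathcal S$ is the trace on $X$ of a $\Sigma^0_n(p)$ set. For
$i\in\omega$ and $q\in\QQ$ let
\[
H_{i,q}=\{(z,x)\in X\mid x_i=\iota(p)+q\}.
\]
These sets are closed in $X$. The complement of their union is a zero-dimensional
$G_\delta$ set, so it is a piece of the required kind.

On $H_{i,q}$ use the projection $\pi$ to $\Ca$, which is a continuous injection.
For $\xi(z)\in H_{i,q}$ we have $p\le_T\xi(z)$ uniformly, and therefore
\[
(p,\xi(z))^{(n-1)}\le_T\xi(z)^{(n-1)}\le_Tz^{(n-1)}
\]
uniformly. By (J1), $\pi(S\cap H_{i,q})$ is $\bS_n$ in $\pi(H_{i,q})$ for each
$S\in\mathcal S$.
\end{proof}

The second lemma serves to make the graph $G_\delta$. It is a simple form of
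Harrington's method of producing $\Pi^0_1$ singletons by repeated jump inversion.
For $k\ge1$, call $v\colon\Ca\to\N$ \emph{$k$-implicit} if there is an effectively
closed $R\subseteq\Ca\times\N$ whose section at $z^{(k)}$ is $\{v(z)\}$ for every
$z$. This holds, for instance, if $v(z)\le_Tz^{(k)}$ uniformly.

\begin{lemma}\label{lem:invert}
Let $k\ge1$ and let $v$ be $(k+1)$-implicit. There are $k$-implicit functions $v_1$
and $v_2$ such that, uniformly in $z$,
\begin{enumerate}[(1)]
\item $(z^{(k)},v_1(z))\equiv_T(z^{(k)},v(z))$;
\item $(z^{(k)},v_2(z))'\equiv_T(z^{(k+1)},v(z))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ witness that $v$ is $(k+1)$-implicit, and write $y=z^{(k)}$.

(1) The relation $(y',g)\in R$ is $\Pi^0_2$ in $(y,g)$. Write it as
$\forall i\,\exists j\,C(y,g,i,j)$ with $C$ decidable. Let $v_1(z)$ be the join of
$v(z)$ and the function sending $i$ to the least $j$ with $C(y,v(z),i,j)$. Being
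the function of least witnesses is a $\Pi^0_1$ condition, so $v_1$ is $k$-implicit.

(2) Given $w\in\N$, define strings $\sigma_s$ and $\tau_s$ as follows. Let
$\sigma_0$ be empty. Let $\tau_s$ be the first extension $\tau$ of $\sigma_s$ such
that one of the boxes enumerated into $U_s$ contains $(y,g)$ for all $g$ extending
$\tau$. If there is none, let $\tau_s=\sigma_s$. Obtain $\sigma_{s+1}$ by appending
$w(s)$ to $\tau_s$, and put $G(y,w)=\bigcup_s\sigma_s$. The construction is
computable from $(y',w)$ and decides at step $s$ whether $(y,G(y,w))\in U_s$. So
$(y,G(y,w))'\le_T(y',w)$ uniformly.

Conversely, for \emph{every} $g\in\N$ the recursion $w(s)=g(|\tau_s|)$ defines a
sequence $w=D(y,g)$, uniformly computable from $(y',g)$, and $D(y,G(y,w))=w$. Hence
$(y,G(y,w))'\equiv_T(y',w)$ uniformly. Moreover $G(y,v(z))$ is the unique $g$ such
that $g=G(y,D(y,g))$ and $(y',D(y,g))\in R$, and this is a $\Pi^0_1$ condition on
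$(y',g)$. So $z\mapsto G(z^{(k)},v(z))$ is $(k+1)$-implicit. Apply (1) to this
function to get $v_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Put $m=n-1\ge2$. Let $M_r$ be the $r$-th machine with two oracles, run on empty
input. We define a function $w\colon\Ca\to\Ca$. If $z=0^r1p$ for some $r\in\omega$
and $p\in\Ca$, and $M_r(z^{(m-1)},0^\omega)$ halts with use $j$ and with an output
$k\notin z^{(m)}$, put $w(z)=0^j1^\omega$. In all other cases put $w(z)=0^\omega$.

From $z^{(m)}$ one uniformly computes a program for $w(z)$. Hence $w$ is
$m$-implicit, and $(z^{(m-1)},w(z))'\le_Tz^{(m)}$ uniformly. Apply
Lemma~\ref{lem:invert}(1) once, and then Lemma~\ref{lem:invert}(2) $m-2$ times.
This gives a $1$-implicit function $v$ with
$(z',v(z))^{(m-2)}\equiv_T(z^{(m-1)},w(z))$ uniformly. Take $\varphi$ and $\psi$
from Proposition~\ref{prop:coding} for $W=\Ca\times\HH$, and put
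\[
\xi(z)=\varphi(z,v(z)),\qquad X=\{\xi(z)\mid z\in\Ca\}.
\]
By (H2) and (H3) we have $\xi(z)'\equiv_T(z',v(z))$ uniformly. Therefore, uniformly
in $z$,
\begin{equation}\label{eq:jumps}\tag{$\dagger$}
\xi(z)^{(m-1)}\equiv_T(z^{(m-1)},w(z))\qquad\text{and}\qquad
\xi(z)^{(m)}\le_Tz^{(m)}.
\end{equation}

\smallskip\noindent\emph{The space $X$ is Polish and $n$-tame.}
Let $R$ witness that $v$ is $1$-implicit. A point $u=(z,x)$ lies in $X$ if and only
if $(z',\psi(u))\in R$ and $u'=\varphi(z,\psi(u))'$. By (H2) and (H3) this is a
$\Pi^0_1$ condition on $u'$. So $X$ is $G_\delta$ by (J1). It is $n$-tame by
\eqref{eq:jumps} and Lemma~\ref{lem:lightface}.

\smallskip\noindent\emph{The space $X$ has dimension $\infty$.}
Otherwise $X=\bigcup_iX_i$, with embeddings $\pi_i\colon X_i\to\Ca$. Choose $z$
such that all $\pi_i$ and $\pi_i^{-1}$ have $z$-computable presentations, and let
$\xi(z)=(z,x)\in X_i$. Then $b=\pi_i(\xi(z))$ is the value at $x$ of a
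$z$-computable code, and $x\le_T(z,b)$. From $(z,b)$ we can compute $y\in\Ca$ digit
by digit so that $x_c\notin I_{y\res(c+1)}$ for every $c$. Then $y=\Phi^z_e(x)$ for
some $e$, although $\iota(y)$ is not a coordinate of $x$. This contradicts (H4).

\smallskip\noindent\emph{A $\bS_m$ set which does not reduce to a $\bS_m$ subset of
$\Ca$.}
By \eqref{eq:jumps} and (J1), the set
\[
A=\{\xi(z)\mid w(z)\ne0^\omega\}
\]
belongs to $\bS_m(X)$. Suppose that $A=f^{-1}(S)$ with $f\in\D_m(X,\Ca)$ and
$S\in\bS_m(\Ca)$. By Theorem~\ref{thm:JR}, $X$ is covered by sets $P_i\in\bS_m(X)$
on which $f$ is continuous. Fix $p$ such that $S$ is $\Sigma^0_m(p)$, the $P_i$ are
traces of uniformly $\Sigma^0_m(p)$ sets, and the maps $f\res P_i$ have uniformly
$p$-computable presentations.

Let $z$ range over the sequences $0^r1p$ with $r\in\omega$. These compute $p$
uniformly. Taking sections of the presentations at $z$, we get a computable
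sequence of indices $e_i$, independent of $r$, such that
$f(\xi(z))=\Phi^z_{e_i}(x)$ whenever $\xi(z)=(z,x)\in P_i$. For such $z$ and $i$,
(H1) and (H4) give
\begin{equation}\label{eq:value}\tag{$\ddagger$}
f(\xi(z))=\iota^{-1}\big(a(z,\sigma)_{2e_i}\big),\qquad\text{where }
\sigma=v(z)\res(2e_i+1).
\end{equation}

Consider the following algorithm with oracles $z^{(m-1)}$ and $w(z)$. Using
\eqref{eq:jumps}, it finds some $i$ with $\xi(z)\in P_i$ and computes the string
$\sigma$ in \eqref{eq:value}. By \eqref{eq:value} and (H1), from $i$ and $\sigma$
it obtains an index for $(p,f(\xi(z)))'\le_Tz'$. By (J2) it then obtains an index
for $(p,f(\xi(z)))^{(m-1)}\le_Tz^{(m-1)}$. Since $S$ is $\Sigma^0_m(p)$, it can
therefore output a number $k$ such that $f(\xi(z))\in S\iff z^{(m-1)}\in U_k$. In
other words,
\[
w(z)\ne0^\omega\iff k\in z^{(m)}.
\]

This algorithm is $M_r$ for some $r$. Take $z=0^r1p$ for this $r$. If
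$w(z)=0^\omega$, then $M_r(z^{(m-1)},0^\omega)$ halts with an output outside
$z^{(m)}$, so $w(z)\ne0^\omega$ by the definition of $w$. If $w(z)=0^j1^\omega$,
then $M_r(z^{(m-1)},0^\omega)$ halts with use $j$ and an output $k\notin z^{(m)}$.
In that case $M_r(z^{(m-1)},w(z))$ has the same output, so $w(z)=0^\omega$. Both
cases are contradictory, and hence $f$ and $S$ do not exist.

\smallskip\noindent\emph{Compactification.}
By Lelek's theorem, $X$ has a metrizable compactification $\hat X$ whose remainder
is covered by countably many zero-dimensional $G_\delta$ subsets of $\hat X$. Since
$X$ is $G_\delta$ in $\hat X$ and $n\ge3$, the space $\hat X$ is $n$-tame. It
contains $X$, so it has dimension $\infty$. Extend $A$ to a set in $\bS_m(\hat X)$.
By the previous step this set violates the conclusion of Lemma~\ref{lem:test}, so
the $\D_m$-hierarchy on $\hat X$ is not very good.
\end{proof}

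\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite[Theorem 5.12 and Section 5.2]{MSS}, we have $\alpha_X=1$ for
zero-dimensional Polish $X$, $\alpha_X\le3$ if $\dim(X)\ne\infty$, and
$\alpha_X\le\omega$ in general. Part (1) now follows from Theorem~\ref{thm:two}.
Part (2) follows from Lemma~\ref{lem:large}, Theorem~\ref{thm:omega} and
\cite[Corollary 5.5]{MSS}. Part (3) follows from Theorems~\ref{thm:tame}
and~\ref{thm:finite}.

By (1), no Polish space has $\alpha_X=2$. This value is taken by the scattered
$\omega$-algebraic domain of \cite[Proposition 5.33]{MSS}: its Wadge hierarchy is
not very good, while all its self-maps belong to $\DW_2$.
\end{proof}

We have not found a topological description of $\alpha_X$ which is valid for every
space of dimension $\infty$. A positive answer to the first question below would
provide one for Polish spaces. The second is a special case of
\cite[Question 5.36(3)]{MSS}.

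\begin{question}
\begin{enumerate}[(1)]
\item Let $3\le n<\omega$. Must a Polish space with a very good $\D_n$-hierarchy be
$n$-tame?
\item Let $X$ be Polish and $2\le n<\alpha_X$. Must the $\D_n$-hierarchy on $X$
contain an infinite antichain?
\end{enumerate}
\end{question}

\begin{thebibliography}{AIMS}

\bibitem[AIMS]{AIMS} U.~Andrews, G.~Igusa, J.~S.~Miller and M.~I.~Soskova,
Characterizing the continuous degrees, \emph{Israel J. Math.} 234 (2019).

\bibitem[dB]{dB} M.~de Brecht, Quasi-Polish spaces, \emph{Ann. Pure Appl. Logic}
164 (2013).

\bibitem[DKSZ]{DKSZ} L.~Ding, T.~Kihara, B.~Semmes and J.~Zhao, Decomposing
functions of Baire class $2$ on Polish spaces, arXiv:1805.11796.

\bibitem[DV]{DV} J.~Duparc and L.~Vuilleumier, The Wadge order on the Scott domain
is not a well-quasi-order, arXiv:1902.09419.

\bibitem[En]{Eng} R.~Engelking, \emph{Theory of Dimensions, Finite and Infinite},
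Heldermann, 1995.

\bibitem[GKN]{GKN} V.~Gregoriades, T.~Kihara and K.~M.~Ng, Turing degrees in Polish
spaces and decomposability of Borel functions, arXiv:1410.1052.

\bibitem[JR]{JR} J.~E.~Jayne and C.~A.~Rogers, First level Borel functions and
isomorphisms, \emph{J. Math. Pures Appl.} 61 (1982).

\bibitem[Ke]{Kec} A.~S.~Kechris, \emph{Classical Descriptive Set Theory}, Springer,
1995.

\bibitem[KP]{KP} T.~Kihara and A.~Pauly, Point degree spectra of represented
spaces, arXiv:1405.6866.

\bibitem[KS]{KS} T.~Kihara and V.~Selivanov, Wadge-like degrees of Borel bqo-valued
functions, arXiv:1909.10835.

\bibitem[KRN]{KRN} K.~Kuratowski and C.~Ryll-Nardzewski, A general theorem on
selectors, \emph{Bull. Acad. Polon. Sci.} 13 (1965).

\bibitem[Le]{Lel} A.~Lelek, On the dimensionality of remainders in
compactifications, \emph{Dokl. Akad. Nauk SSSR} 160 (1965).

\bibitem[Lo]{Lou} A.~Louveau, A separation theorem for $\Sigma^1_1$ sets,
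\emph{Trans. Amer. Math. Soc.} 260 (1980).

\bibitem[Mi]{Mil} J.~S.~Miller, Degrees of unsolvability of continuous functions,
\emph{J. Symbolic Logic} 69 (2004).

\bibitem[Mo]{Mos} Y.~N.~Moschovakis, \emph{Descriptive Set Theory}, second edition,
Amer. Math. Soc., 2009.

\bibitem[MR]{MR} L.~Motto Ros, On the structure of finite level and
$\omega$-decomposable Borel functions, arXiv:1206.0795.

\bibitem[MSS]{MSS} L.~Motto Ros, P.~Schlicht and V.~Selivanov, Wadge-like
reducibilities on arbitrary quasi-Polish spaces, \emph{Math. Structures Comput.
Sci.} 25 (2015). Numbering follows arXiv:1204.5338.

\bibitem[PS]{PS} J.~Pawlikowski and M.~Sabok, Decomposing Borel functions and
structure at finite levels of the Baire hierarchy, \emph{Ann. Pure Appl. Logic} 163
(2012).

\bibitem[Pe]{Peq} Y.~Pequignot, A Wadge hierarchy for second countable spaces,
\emph{Arch. Math. Logic} 54 (2015).

\bibitem[Sc]{Sch} P.~Schlicht, Continuous reducibility and dimension of metric
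spaces, arXiv:1703.10144.

\bibitem[Se]{Sem} B.~Semmes, \emph{A Game for the Borel Functions}, Ph.D. thesis,
University of Amsterdam, 2009.

\bibitem[SS]{SS} R.~A.~Shore and T.~A.~Slaman, Defining the Turing jump,
\emph{Math. Res. Lett.} 6 (1999).

\bibitem[So]{Soa} R.~I.~Soare, \emph{Turing Computability: Theory and
Applications}, Springer, 2016.

\end{thebibliography}

\end{document}
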